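\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{Lemme}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\q}{\mathbf{q}}

\title[Singular vectors on nondegenerate manifolds]{Singular vectors on nondegenerate manifolds have positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Singular vectors form a set of measure zero on any nondegenerate submanifold of $\R^n$. Can this set have the same Hausdorff dimension as the manifold? We prove that it cannot: on nondegenerate curves and on nondegenerate analytic manifolds, its codimension is at least $1/(2(n+1)^2)$. On a plane curve with non-vanishing curvature, its dimension is at most $2/3$. Both bounds hold for the larger set of vectors which are singular on average. We deduce bounds for the set of real numbers whose uniform exponents of approximation exceed Dirichlet's value.
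\end{abstract}

\maketitle

\section{Introduction}

In 1926, Khintchine~\cite{Khintchine} discovered that for some vectors with rationally independent coordinates, the constant in Dirichlet's theorem can be made arbitrarily small. A vector $\x\in\R^n$ is said to be \emph{singular} if, for any $\eps>0$, the system
$$|q_0+\q\cdot\x|\le \eps Q^{-n},\qquad 0<\|\q\|_\infty\le Q$$
has a solution $(q_0,\q)\in\Z^{n+1}$ for all sufficiently large $Q$. Throughout the paper we let $N=n+1$ and
$$\Delta(\x,\tau)=\min_{(q_0,\q)\in\Z^N\setminus\{0\}}\max\big(2^{n\tau/N}|q_0+\q\cdot\x|,\ 2^{-\tau/N}\|\q\|_\infty\big).$$
Then $\x$ is singular if and only if $\Delta(\x,\tau)\to0$ as $\tau\to+\infty$ (see~\cite{Dani}). It is \emph{singular on average} if, for any $\eta>0$, the positive integers $\tau$ such that $\Delta(\x,\tau)\ge\eta$ have density zero. For $n\ge2$, Cheung~\cite{Cheung} and Cheung and Chevallier~\cite{CC} proved that singular vectors have Hausdorff dimension $n-\frac{n}{n+1}$. Kadyrov, Kleinbock, Lindenstrauss and Margulis~\cite{KKLM} obtained the same upper bound for vectors which are singular on average.

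\bigskip

Less is known when $\x$ is restricted to a submanifold. Almost no point is singular on the parabola (Davenport and Schmidt~\cite{DS}), on smooth curved arcs in the plane (Baker~\cite{Baker}), and on any nondegenerate manifold (Kleinbock and Weiss~\cite{KW}; see also Shah~\cite{Shah}). On the other hand, non-trivial singular vectors do exist on the parabola~\cite{Roy} and on analytic manifolds of dimension at least $2$ which lie in no rational hyperplane~\cite{KMW}.

The closest upper bounds for the dimension are those of Shah and Yang~\cite{SY} for affine subspaces, and those of Khalil~\cite{Khalil} for curves tangent to copies of $\mathrm{SL}_2$ which lie in no proper parabolic subgroup. Neither applies to a nondegenerate curve in $\R^n$ with $n\ge2$. To our knowledge, it was an open problem whether the singular vectors on such a curve can have dimension $1$, even for the parabola. We solve this problem in any dimension.

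\begin{Th}\label{th1}
Let $M\subset\R^n$ be one of the following:
\begin{itemize}
\item[$\bullet$] a curve parametrized by a map $f$ of class $C^{n+1}$ such that $\det(f',\ldots,f^{(n)})$ does not vanish;
\item[$\bullet$] a connected real analytic submanifold contained in no affine hyperplane.
\end{itemize}
Then the set of points of $M$ which are singular on average has packing dimension, and therefore Hausdorff dimension, at most
$$\dim M-\frac{1}{2(n+1)^2}.$$
\end{Th}

Some nondegeneracy assumption is needed, since every point of a rational hyperplane is singular. In the plane, the method gives a much better bound.

\begin{Th}\label{th2}
On a plane curve of class $C^3$ with non-vanishing curvature, the set of points which are singular on average has Hausdorff dimension at most $2/3$ and packing dimension at most $3/4$.
\end{Th}

We do not determine the exact Hausdorff dimension. If the codimension were the same as in $\R^n$, it would be $\dim M-\frac{n}{n+1}$, that is $1/3$ for a plane curve.

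\bigskip

As in~\cite{KKLM,Khalil,SY}, the proofs use a height function on lattices which decreases on average, an idea due to Eskin, Margulis and Mozes~\cite{EMM}. The exponents $j(N-j)$ below are those of Benoist and Quint~\cite{BQ}. The difficulty is that a short arc looks like a segment, so that a rational hyperplane almost tangent to it may remain a good approximation on the whole arc. To account for such hyperplanes, we follow at each scale a whole family of lattices, which measure how small a linear form is on an entire interval. Convex bodies involving derivatives are classical in this subject (see~\cite{BKM}). The new point is Lemma~\ref{lemkey}: each covolume at a given scale is exponentially larger than the covolume of the same subgroup in a \emph{neighbouring} lattice of the family at the previous scale.

\bigskip

We prove Theorem~\ref{th1} in Section~\ref{secdem}, and give applications to uniform exponents in \S~\ref{secexp}. In \S~\ref{secplan} we refine Lemma~\ref{lemkey} for plane curves, deduce Theorem~\ref{th2}, and conclude with some questions.

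\section{Proof of Theorem~\ref{th1}}\label{secdem}

We write $x_+=\max(x,0)$, $\delta_j=j(N-j)$ and $\theta=1/(2N^2)$. Logarithms are in base $2$, and $\|\cdot\|$ is the Euclidean norm on $\R^N$ and on its exterior powers. Coordinates in $\R^N$ are indexed by $0,\ldots,n$.

\subsection{A family of lattices}

Let $J$ be a compact dyadic interval and $f=(f_1,\ldots,f_n):J\to\R^n$ a map of class $C^{n+1}$. We let $f_0=1$ and
$$D(s)=\big(f_l^{(i)}(s)\big)_{0\le i,l\le n}.$$
We say that $f$ is \emph{$A$-regular} if $D(s)$ is invertible on $J$, and if the entries of $D(s)^{-1}$ and the derivatives of the $f_l$ of order $0,\ldots,n+1$ are bounded by $A$. We assume that this holds.

For $a\ge\tau\ge1$, let
$$t_i=(a-i\tau)_+,\qquad u=t_0+\cdots+t_n,\qquad g_{\tau,a}=\mathrm{diag}\big(2^{t_i-u/N}\big)_{0\le i\le n}.$$
This matrix has determinant $1$, and does not depend on $a$ when $a\ge n\tau$. We shall use the lattices $g_{\tau,a}D(s)\Z^N$ with $\tau\le a\le n\tau$. For $a=\tau$, the first minimum of this lattice is comparable to $\Delta(f(s),\tau)$.

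In what follows $T$ is a positive integer, $\tau\ge nT$ is an integer large enough in terms of $T$ and $A$, and
$$\rho=2^{-\tau},\qquad \tau'=\tau+T.$$
The constants implied by $\ll$ and $\asymp$ may depend on $n$, $A$ and the exponents $\beta,\kappa$ introduced below, but not on $T$ or $\tau$. Constants denoted by $C_T$ may also depend on $T$.

Let $S$ be the matrix defined by $(Sv)_i=v_{i+1}$ for $i<n$ and $(Sv)_n=0$. If we attach to $v\in\R^N$ the polynomial $p(y)=\sum_i v_iy^i/i!$, then $(e^{yS}v)_i=p^{(i)}(y)$.

\begin{Lemme}\label{lemloc}
Let $[s,s+\rho]\subset J$, $0\le y\le\rho$, $\tau\le a\le n\tau$ and $\tau'\le a'\le n\tau'$. For any non-zero $w\in\bigwedge^j\R^N$ we have:
\begin{enumerate}
\item[$(i)$] $\|g_{\tau',a'}D(s+y)w\|\asymp\|g_{\tau',a'}e^{yS}D(s)w\|$;
\item[$(ii)$] $\|g_{\tau,a}D(s+y)w\|\asymp\|g_{\tau,a}D(s)w\|$;
\item[$(iii)$] if $|a-a'|\le nT$, the quotient $\|g_{\tau',a'}D(s+y)w\|/\|g_{\tau,a}D(s)w\|$ lies between $C_T^{-1}$ and $C_T$.
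\end{enumerate}
\end{Lemme}

\begin{proof}
Taylor's formula gives $D(s+y)=(1+R)e^{yS}D(s)$, where the $i$-th row of $R$ is $O(\rho^{N-i})$. The numbers $t_i'=(a'-i\tau')_+$ satisfy $0\le t'_i\le(n-i)\tau'$. Hence the entries of $g_{\tau',a'}Rg_{\tau',a'}^{-1}$ are $O(2^{nT-\tau})$, and $(i)$ follows since $\tau$ is large.

The same argument applies to $g_{\tau,a}$. Moreover $t_i-t_l\le(l-i)\tau$ for $i\le l$, so that the matrices $g_{\tau,a}e^{\pm yS}g_{\tau,a}^{-1}$ are bounded. This proves $(ii)$. Finally $(iii)$ follows from $(ii)$, because $|t_i'-t_i|\le 2nT$.
\end{proof}

\subsection{Growth of covolumes}

The following lemma is the main step of the proof. It does not involve the curve.

\begin{Lemme}\label{lemkey}
Let $1\le j\le n$ and let $w\in\bigwedge^j\R^N$ be decomposable. For any integer $a'\in[\tau',n\tau']$ there is an integer $a\in[\tau,n\tau]$ such that $|a-a'|\le nT$ and
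$$\sup_{0\le y\le\rho}\|g_{\tau',a'}e^{yS}w\|\gg 2^{\theta\delta_jT}\,\|g_{\tau,a}w\|.$$
\end{Lemme}

\begin{proof}
Consider the second Euclidean norm $\|v\|_\rho=(\sum_i\rho^{2i}v_i^2)^{1/2}$. We may assume that $w=v_1\wedge\cdots\wedge v_j$, where the vectors $v_l$ are orthonormal for $\|\cdot\|$ and orthogonal for $\|\cdot\|_\rho$. Write $\|v_l\|_\rho=2^{-e_l}$ with $e_1\le\cdots\le e_j$. Then
\begin{equation}\label{eqel}
(l-1)\tau\le e_l\le n\tau .
\end{equation}
The upper bound is clear. The lower bound holds because the span of $v_1,\ldots,v_l$ contains a non-zero vector whose first $l-1$ coordinates vanish.

We have $\|2^{u/N}g_{\tau,a}v\|^2\asymp\|v\|^2+2^{2a}\|v\|_\rho^2$, and the $v_l$ are orthogonal for the right-hand side. Therefore, for any real $a\ge\tau$,
\begin{equation}\label{eqold}
\log\|g_{\tau,a}w\|=\sum_{l=1}^j(a-e_l)_+-\frac jN\sum_{i=0}^n(a-i\tau)_++O(1).
\end{equation}

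Let $p_l$ be the polynomial attached to $v_l$, and let $1\le m\le j$. The polynomials $2^{e_l}p_l(\rho x)$ have orthonormal coefficient vectors in the basis $(x^i/i!)$. Linearly independent polynomials have a non-zero Wronskian, so that by compactness
$$\sup_{0\le y\le\rho}|\mathrm{Wr}(p_1,\ldots,p_m)(y)|\gg 2^{\binom m2\tau-e_1-\cdots-e_m}.$$
The contraction of $e^{yS}w$ with the first $m$ coordinate forms is
$$\sum_{|K|=m}\pm\,\mathrm{Wr}\big((p_l)_{l\in K}\big)(y)\ e^{yS}\bigwedge_{l\notin K}v_l ,$$
and its norm is $\gg|\mathrm{Wr}(p_1,\ldots,p_m)(y)|$. Up to sign, its coordinates are those of $e^{yS}w$ indexed by the sets which contain $\{0,\ldots,m-1\}$. Put $u'=\sum_it_i'$. Since $t_i'\ge0$ and $t_i'\ge a'-i\tau-iT$, we obtain
$$\log\sup_y\|g_{\tau',a'}e^{yS}w\|\ge\sum_{l=1}^m\big(a'-(l-1)T-e_l\big)-\frac{ju'}N-O(1).$$
This inequality also holds for $m=0$. The terms of the sum decrease with $l$, so the best choice of $m$ gives
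\begin{equation}\label{eqnew}
\log\sup_y\|g_{\tau',a'}e^{yS}w\|\ge\sum_{l=1}^j\big(a'-(l-1)T-e_l\big)_+-\frac jN\sum_{i=0}^n(a'-i\tau-iT)_+-O(1).
\end{equation}

It remains to compare \eqref{eqold} and \eqref{eqnew}. Let $z_l=(a'-e_l)/T$ and $\zeta_i=(a'-i\tau)/T$, so that $z_l\le\zeta_{l-1}$ by \eqref{eqel}. We set
$$F(x)=\sum_{l=1}^j(z_l-x)_+,\qquad F^*=\sum_{l=1}^j(z_l-l+1)_+,$$
$$G(x)=\sum_{i=0}^n(\zeta_i-x)_+,\qquad G^*=\sum_{i=0}^n(\zeta_i-i)_+ .$$
It is enough to find $x\in[0,\min(n,\zeta_1)]$ such that
\begin{equation}\label{eqgoal}
F(x)-F^*-\frac jN\big(G(x)-G^*\big)\le-\theta\delta_j .
\end{equation}
Indeed $a=a'-xT$ is then at least $\tau$ and satisfies the required inequality. Replacing $a$ with $\min(\lceil a\rceil,n\tau)$ changes $\|g_{\tau,a}w\|$ by a bounded factor and keeps $|a-a'|\le nT$.

We have $\zeta_0>n$, $\zeta_1\ge1$ and $\zeta_n\le n$. Let $k\in\{1,\ldots,n\}$ be the least index such that $\zeta_k\le n$. Then $k\le\zeta_1$, and $\zeta_i\le0$ for $i>k$ because $\tau\ge nT$. Let $\mu_i=\min(\zeta_i,i)$. For $0\le x\le k$ we have
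\begin{equation}\label{eqG}
G(x)-G^*=\sum_{i=0}^{k-1}(i-x)+\big(\mu_k-\min(\zeta_k,x)\big),
\end{equation}
and the last term is non-negative. In particular
$$G(1/2)\ge G^*\qquad\text{and}\qquad G(k)\le G^*-1;$$
for $k=1$, the first inequality uses $\zeta_1\ge1$.

We claim that for $0\le x\le k$,
\begin{equation}\label{eqF}
F(x)-F^*\le\max\big(-z_1,\ -x,\ G(x)-G^*\big).
\end{equation}
There is an integer $m\ge0$ such that $F(x)=\sum_{l\le m}(z_l-x)$. If $m=0$, then $F(x)-F^*=-F^*\le-z_1$. If $m\ge1$, we use
$$z_l=(z_l-l+1)_++\min(z_l,l-1)\le(z_l-l+1)_++\mu_{l-1}$$
to get $F(x)-F^*\le\Sigma_m$, where $\Sigma_m=\sum_{i<m}(\mu_i-x)$. For $1\le m\le k$ we have $\Sigma_m=\binom m2-mx$, which is convex in $m$; hence $\Sigma_m\le\max(\Sigma_1,\Sigma_k)$. For $m>k$ we have $\Sigma_m\le\Sigma_{k+1}$. Now $\Sigma_1=-x$, while $\Sigma_k$ and $\Sigma_{k+1}$ are at most $G(x)-G^*$ by \eqref{eqG}. This proves \eqref{eqF}.

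Let $\eta=j/(2N)<1/2$. If $z_1\le\eta$, we take $x=\eta$. Then $F(x)=0$ and
$$G(x)-G^*\ge G(\eta)-G(1/2)\ge\tfrac12-\eta .$$
The left-hand side of \eqref{eqgoal} is therefore at most $-\frac jN(\frac12-\eta)=-\theta\delta_j$.

If $z_1>\eta$, we choose $x\in[1/2,k]$ such that $G(x)=G^*-\eta$. Then \eqref{eqF} gives $F(x)-F^*\le-\eta$, and the left-hand side of \eqref{eqgoal} is at most $-\eta(1-\frac jN)=-\theta\delta_j$.
\end{proof}

\subsection{The height function}

Let $I=[s,s+\rho)\subset J$ be a dyadic interval. For a subgroup $\Gamma$ of $\Z^N$, we denote by $\|\Gamma\|_{I,a}$ the covolume of $g_{\tau,a}D(s)\Gamma$ in its span. We set
$$h(I,a)=\max\Big(1,\ \max_{1\le j\le n}\ \max_{\mathrm{rank}\,\Gamma=j}\|\Gamma\|_{I,a}^{-1/\delta_j}\Big),$$
and for $\beta,\kappa>0$,
$$\Phi_{\beta,\kappa}(I)=\sum_{a=\tau}^{n\tau}2^{-\kappa(a-\tau)}h(I,a)^\beta\ \ge1 .$$
The term $a=\tau$ and Lemma~\ref{lemloc}~$(ii)$ show that
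\begin{equation}\label{eqDelta}
\Delta(f(s'),\tau)\gg\Phi_{\beta,\kappa}(I)^{-n/\beta}\qquad\text{for any }s'\in I .
\end{equation}
We denote by $\E$ the mean value over the $2^T$ dyadic intervals $I'\subset I$ of length $2^{-\tau'}$. The next lemma is a form of the argument of~\cite[\S~5]{EMM}.

\begin{Lemme}\label{lemiso}
Let $a'\in[\tau',n\tau']$ be an integer and $a_0=\min(a',n\tau)$. There are decomposable elements $w_j\in\bigwedge^j\R^N$, for $1\le j\le n$, such that
$$\|g_{\tau,a}w_j\|\ge h(I,a)^{-\delta_j}\qquad\text{for all }a\in[\tau,n\tau]$$
and
$$\E\,h(I',a')^\beta\ll\sum_{j=1}^n\frac1\rho\int_0^\rho\|g_{\tau',a'}e^{yS}w_j\|^{-\beta/\delta_j}\,dy+2^{-T}h(I,a_0)^\beta+C_T .$$
\end{Lemme}

\begin{proof}
In this proof we write $\|\Gamma\|=\|\Gamma\|_{I,a_0}$ and $h=h(I,a_0)$. Let $\Gamma_j$ be a subgroup of rank $j$ with $\|\Gamma_j\|$ minimal; it is primitive. Let $w_j$ be the exterior product of a basis of $D(s)\Gamma_j$. The first assertion holds by definition of $h(I,a)$.

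Let $\Gamma\ne\Gamma_j$ be another primitive subgroup of rank $j$. Then $\Gamma\cap\Gamma_j$ and $\Gamma+\Gamma_j$ have ranks $j-i$ and $j+i$ for some $i\ge1$. We use the classical inequality
$$\|\Gamma\cap\Gamma_j\|\,\|\Gamma+\Gamma_j\|\le\|\Gamma\|\,\|\Gamma_j\|$$
(see~\cite[Lemma~5.6]{EMM}). Subgroups of rank $0$ or $N$ have covolume $\gg1$, and $\delta_{j-i}+\delta_{j+i}=2\delta_j-2i^2$. Hence
$$\|\Gamma\|^2\ge\|\Gamma\|\,\|\Gamma_j\|\gg h^{-2\delta_j+2}.$$
By Lemma~\ref{lemloc}~$(iii)$, we deduce that for any $I'$,
$$\|\Gamma\|_{I',a'}^{-\beta/\delta_j}\le C_T\,h^{\beta(1-1/\delta_j)}\le2^{-T}h^\beta+C_T ,$$
with a larger constant $C_T$ in the last expression.

There remain the subgroups $\Gamma_j$ themselves. By Lemma~\ref{lemloc}~$(ii)$ at the scale $\tau'$, and then $(i)$, we have $\|\Gamma_j\|_{I',a'}\asymp\|g_{\tau',a'}e^{yS}w_j\|$ whenever $s+y\in I'$. The lemma follows.
\end{proof}

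We turn such inequalities into measure estimates as in~\cite{KKLM}. Fix a dyadic interval $J_0\subset J$ and an integer $\tau_0$ with $2^{-\tau_0}\le|J_0|$. Let $\tau_m=\tau_0+mT$, and let $I_m(s)$ be the dyadic interval of length $2^{-\tau_m}$ which contains $s$.

\begin{Lemme}\label{lemdrift}
Let $0<\lambda\le1/2$ and $b>0$. Let $\Phi\ge1$ be a function on dyadic intervals, and call $I$ \emph{good} if $\E\,\Phi(I')\le\lambda\Phi(I)+b$. There are $R,\nu>0$, depending only on $\lambda$ and $b$, with the following property. Let $E_m$ be the set of $s\in J_0$ such that $I_0(s),\ldots,I_{m-1}(s)$ are good and at most $\nu m$ of them satisfy $\Phi<R$. Then
$$\int_{E_m}\Phi(I_m(s))\,ds\le(3\lambda)^m\int_{J_0}\Phi(I_0(s))\,ds .$$
\end{Lemme}

\begin{proof}
Let $R=b/\lambda$ and $K=1+b$. A good interval satisfies $\E\,\Phi(I')\le K\Phi(I)$, and even $\E\,\Phi(I')\le2\lambda\Phi(I)$ if $\Phi(I)\ge R$. Let $k_m(s)$ be the number of $l<m$ such that $\Phi(I_l(s))<R$. The integral of
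$$\Phi(I_m(s))\,(2\lambda)^{-m}(2\lambda/K)^{k_m(s)},$$
over those $s$ for which $I_0(s),\ldots,I_{m-1}(s)$ are good, is then a non-increasing function of $m$. We conclude by choosing $\nu$ such that $(K/2\lambda)^\nu\le3/2$.
\end{proof}

\begin{Prop}\label{propmes}
Let $\eps>0$. There are positive integers $T,\tau_0$ and positive numbers $\eta,\nu,C$, depending only on $n,A,J,\eps$, with the following property. For any $A$-regular map $f$ on $J$ and any $m\ge1$, the set of $s\in J$ such that
$$\#\{0\le l<m:\ \Delta(f(s),\tau_l)\ge\eta\}\le\nu m$$
has measure at most $C\,2^{-(\theta-\eps)mT}$.
\end{Prop}

\begin{proof}
We may assume $\eps<\theta$. Let $0<\beta<1$. The coordinates of $g_{\tau',a'}e^{yS}w_j$ are polynomials in $y$ of degree at most $\delta_j$. If $p$ is a polynomial of degree at most $\delta$, then $|p|\le t\sup|p|$ only on a proportion $O(t^{1/\delta})$ of a given interval. Therefore
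$$\frac1\rho\int_0^\rho\|g_{\tau',a'}e^{yS}w_j\|^{-\beta/\delta_j}\,dy\ll\Big(\sup_y\|g_{\tau',a'}e^{yS}w_j\|\Big)^{-\beta/\delta_j}.$$
Lemmas~\ref{lemkey} and~\ref{lemiso} now give
$$\E\,h(I',a')^\beta\ll2^{-\beta\theta T}\sum_{|a-a'|\le nT}h(I,a)^\beta+C_T ,$$
where $a$ runs through integers of $[\tau,n\tau]$. We multiply by $2^{-\kappa(a'-\tau')}$ and sum over $a'$. Since $a-\tau\le a'-\tau'+NT$ in each term, we obtain
$$\E\,\Phi_{\beta,\kappa}(I')\ll T\,2^{-(\beta\theta-N\kappa)T}\,\Phi_{\beta,\kappa}(I)+C_T .$$
It is important here that the weights are summable, so that $C_T$ does not depend on $\tau$.

Choose $\beta$ close to $1$, $\kappa$ small, then $T$ large and finally $\tau_0$ large. All intervals of length at most $2^{-\tau_0}$ are then good, with $3\lambda=2^{-(\theta-\eps)T}$. On intervals of length $2^{-\tau_0}$, the function $\Phi_{\beta,\kappa}$ is bounded uniformly in $f$. The proposition follows from Lemma~\ref{lemdrift} and \eqref{eqDelta}.
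\end{proof}

\subsection{End of the proof}

The statement is local, so we may assume that $M=\varphi(U)$, where $U\subset\R^d$ is open and connected and $\varphi$ is an immersion. We first construct a polynomial map $\gamma:\R\to\R^d$ with $\gamma(0)=0$ such that
$$W(x)=\det\Big(\frac{d^i}{dy^i}\,\varphi(x+\gamma(y))\Big|_{y=0}\Big)_{1\le i\le n}$$
vanishes only on a set of packing dimension at most $d-1$. In the first case of the theorem, $\gamma(y)=y$ will do.

In the analytic case we use a fibering argument going back to Sprind\v{z}uk~\cite{Sprindzuk}. Let $x_0\in U$. For some integer $L\ge2$, the Taylor polynomials of $1,\varphi_1,\ldots,\varphi_n$ at $x_0$, truncated in total degree $<L$, are linearly independent. Let
$$\gamma_0(y)=\big(y^{L^d+L^{i-1}}\big)_{1\le i\le d}.$$
This substitution maps the monomials of degree $<L$ to distinct powers of $y$ with exponents $<L^{d+1}$, and all other monomials to multiples of $y^{L^{d+1}}$. Hence $1$ and the functions $\varphi_l(x_0+\gamma_0(y))$ are linearly independent, and their Wronskian is non-zero at some small $y_0$. We take $\gamma(y)=\gamma_0(y_0+y)-\gamma_0(y_0)$. Then $W$ is analytic and not identically zero, as required.

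It is now enough to work near a point where $W\ne0$. There are concentric compact balls $B\subset B_1\subset B_2$ around this point, with increasing radii, and a dyadic interval $J$ with left endpoint $0$, such that $B_1-\gamma(J)\subset B_2$ and all the maps $y\mapsto\varphi(x+\gamma(y))$, for $x\in B_2$, are $A$-regular on $J$ with the same $A$.

Fix $\eps>0$ and apply Proposition~\ref{propmes}. Let $X_m(\eta)$ be the set of $x\in B_1$ such that $\Delta(\varphi(x),\tau_l)\ge\eta$ for at most $\nu m$ indices $l<m$. Fubini's theorem gives
$$|J|\,|X_m(\eta)|=\int_{B_2}\big|\{y\in J:\ x+\gamma(y)\in X_m(\eta)\}\big|\,dx\le C\,|B_2|\,2^{-(\theta-\eps)mT}.$$
If $x,x'\in B_1$ satisfy $\|x-x'\|\le2^{-\tau_m}$, then $\Delta(\varphi(x'),\tau)\le C_1\Delta(\varphi(x),\tau)$ for all $\tau\le\tau_m$, where $C_1$ depends only on $\varphi$ and $B_1$. For large $m$, the $2^{-\tau_m}$-neighbourhood of $B\cap X_m(\eta/C_1)$ is therefore contained in $X_m(\eta)$. It follows that each set
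$$B\cap\bigcap_{m\ge m_0}X_m(\eta/C_1)$$
has upper box dimension at most $d-\theta+\eps$. Any $x\in B$ such that $\varphi(x)$ is singular on average belongs to one of these countably many sets. Since $\eps$ is arbitrary, Theorem~\ref{th1} is proved.\qed

\section{Consequences for uniform exponents}\label{secexp}

Let $\xi\in\R$. The uniform exponent $\widehat w_n(\xi)$ is the supremum of the numbers $w$ such that, for all large $H$, some non-zero $P\in\Z[X]$ of degree at most $n$ and height at most $H$ satisfies $|P(\xi)|\le H^{-w}$. The exponent $\widehat\lambda_n(\xi)$ is the supremum of the numbers $\lambda$ such that, for all large $H$, some integer $q\in[1,H]$ makes all of $q\xi,\ldots,q\xi^n$ lie within $H^{-\lambda}$ of integers.

For fixed $w>n$, the dimension of the set where $\widehat w_n\ge w$ can be bounded using the ordinary exponent, by combining the inequality of Marnat and Moshchevitin~\cite{MM} with Bernik's theorem~\cite{Bernik}. However, this bound tends to $1$ as $w\to n$. Our results give a bound which does not depend on $w$.

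\begin{Cor}
The set of $\xi\in\R$ such that $\widehat w_n(\xi)>n$ or $\widehat\lambda_n(\xi)>1/n$ has Hausdorff dimension at most $1-\frac1{2(n+1)^2}$. For $n=2$, its dimension is at most $2/3$.
\end{Cor}

Indeed either inequality implies that $(\xi,\ldots,\xi^n)$ is singular; for the second one, this follows from Khintchine's transference principle~\cite{Khintchine}. The curve $\xi\mapsto(\xi,\ldots,\xi^n)$ has a constant non-zero Wronskian, so Theorems~\ref{th1} and~\ref{th2} apply.

\section{Plane curves}\label{secplan}

In this section $n=2$, so that $\delta_1=\delta_2=2$. The proof of Theorem~\ref{th2} rests on the fact that the worst behaviour of covolumes, caused by a double root, occurs only when $a'$ is close to its largest value $2\tau'$.

\subsection{A refinement of Lemma~\ref{lemkey}}

\begin{Lemme}\label{lemplan}
Let $w$ be a non-zero element of $\R^3$ or $\bigwedge^2\R^3$. There is a function $\omega:[0,\rho]\to[2^{-T},1]$ with
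$$\frac1\rho\int_0^\rho\frac{dy}{\omega(y)}\ll T$$
such that, for any integer $a'\in[\tau',2\tau']$ and any $y\in[0,\rho]$, one of the following assertions holds:
\begin{enumerate}
\item[$(i)$] there is an integer $a\in[\tau,2\tau]$ with $a'-T\le a\le a'$ and
$$\|g_{\tau',a'}e^{yS}w\|\gg2^{T/3}\omega(y)^{2/3}\|g_{\tau,a}w\|;$$
\item[$(ii)$] we have $a'>2\tau$ and
$$\|g_{\tau',a'}e^{yS}w\|\gg2^{T/3}\omega(y)^{4/3}\|g_{\tau,2\tau}w\|.$$
\end{enumerate}
\end{Lemme}

\begin{proof}
If $w\in\R^3$, let $p$ be the attached polynomial. If $w\in\bigwedge^2\R^3$, let $p(y)=w_{01}+w_{02}y+w_{12}y^2/2$. In both cases, the coordinates of $e^{yS}w$ are $p(y),p'(y),p''$. Put
$$Z=\rho^2|p''|,\qquad V=\max(\rho|p'(0)|,Z),\qquad U=\max(|p(0)|,V).$$
Define $Z',V',U'$ in the same way, with $0$ replaced by $y$ and $\rho$ by $2^{-T}\rho$; thus $Z'=2^{-2T}Z$. Write $a=2\tau-\sigma$ and $a'=2\tau'-\sigma'$, where $0\le\sigma\le\tau$ and $0\le\sigma'\le\tau'$. A direct computation gives
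\begin{equation}\label{eqnorms}
\|g_{\tau,a}w\|\asymp
\begin{cases}
2^{\tau-\sigma/3}\max(U,2^\sigma Z)&\text{in degree }1,\\
2^{\tau-2\sigma/3}\max(U,2^\sigma V)&\text{in degree }2.
\end{cases}
\end{equation}
The same formulas, with primes on all letters, hold for $\|g_{\tau',a'}e^{yS}w\|$.

Let $\omega=\omega(y)$ be the distance from $y/\rho$ to the set of complex roots of $p(\rho x)$ and of its derivative, truncated to the range $[2^{-T},1]$; we ignore the derivative if it is zero. There are at most three such roots, so the integral bound holds.

Now $U'$ is comparable to the maximum of $|p(\rho x)|$ on $[y/\rho,y/\rho+2^{-T}]$, and this interval contains a point at distance $\gg\omega$ from all the roots. Factoring $p$ and $p'$ gives
$$U'\gg\omega^2U\qquad\text{and}\qquad V'\gg2^{-T}\omega V .$$
Let $c>0$ be a small absolute constant. If $Z\le cU$, then $p(\rho x)$ has at most one root of modulus at most $3$, so that $U'\gg\omega U$. If $V\le cU$, it has no such root, so that $U'\gg U$. We write $\omega=2^{-\ell}$, with $0\le\ell\le T$.

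\medskip

\noindent\emph{Degree $1$.} Let $\sigma=\sigma'-2T+\ell$; then $\sigma\le\tau$ and $2^{\sigma'}Z'=\omega2^\sigma Z$. Assume that $\sigma\ge0$. Distinguishing the cases $Z\le cU$ and $Z>cU$, we find
$$\max(U',2^{\sigma'}Z')\gg\omega\max(U,2^\sigma Z).$$
Since $2^{T-(\sigma'-\sigma)/3}\omega=2^{T/3}\omega^{2/3}$, Eq.~\eqref{eqnorms} gives $(i)$ with $a=a'-\ell$, which we round to an integer.

Assume now that $\sigma<0$, so that $\sigma'<2T$ and $a'>2\tau$. Then
$$\max(U',2^{\sigma'}Z')\gg\omega^{4/3}2^{(\sigma'-2T)/3}U .$$
Indeed, if $Z\le cU$ this follows from $U'\gg\omega U$. Otherwise the left-hand side is $\gg U\max(\omega^2,2^{\sigma'-2T})$, and we take the geometric mean with weights $2/3$ and $1/3$. This gives $(ii)$, because $\|g_{\tau,2\tau}w\|\asymp2^\tau U$.

\medskip

\noindent\emph{Degree $2$.} Let $\sigma=\sigma'-T-\ell$; then $\sigma\le\tau$ and $2^{\sigma'}V'\gg2^\sigma V$. Assume that $\sigma\ge0$. Distinguishing the cases $V\le cU$ and $V>cU$, we find
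$$\max(U',2^{\sigma'}V')\gg\max(U,2^\sigma V).$$
Since $2^{T-2(\sigma'-\sigma)/3}=2^{T/3}\omega^{2/3}$, we obtain $(i)$ with $a=a'-T+\ell$, rounded to an integer.

If $\sigma<0$, we have again $a'>2\tau$, and
$$\max(U',2^{\sigma'}V')\gg\omega^{4/3}2^{2(\sigma'-T)/3}U .$$
Indeed, if $V\le cU$ then $U'\gg U$, while the right-hand side is at most $\omega^{2/3}U$. Otherwise the left-hand side is $\gg U\max(\omega^2,2^{\sigma'-T}\omega)$, and we take the geometric mean with weights $1/3$ and $2/3$. This gives $(ii)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}

We may assume that the curve is given by an $A$-regular map on a dyadic interval $J$. Fix a small $\eps>0$. We apply Lemma~\ref{lemiso} with two different exponents $\beta$. All the indices $a$ which occur, including $a_0$ and the index $2\tau$ in case $(ii)$ of Lemma~\ref{lemplan}, satisfy $a'-2T\le a\le a'$. In particular
$$2^{-\kappa(a'-\tau')}\le2^{\kappa T}\,2^{-\kappa(a-\tau)}.$$

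For $\beta=3/2$, the norms in Lemma~\ref{lemiso} are raised to the power $-3/4$. Both cases of Lemma~\ref{lemplan} then give a factor at most $2^{-T/4}/\omega(y)$. Summing over $a'$ with $\kappa=\eps$, we obtain
\begin{equation}\label{eqdrift1}
\E\,\Phi_{3/2,\eps}(I')\ll T^2\,2^{-(1/4-\eps)T}\,\Phi_{3/2,\eps}(I)+C_T .
\end{equation}

For $\beta=3$, the norms are raised to the power $-3/2$. If $a'\le2\tau$, then case $(i)$ holds and gives a factor $2^{-T/2}/\omega(y)$. If $a'>2\tau$, we simply use $h(I',a')\le C_T\,h(I,2\tau)$, which follows from Lemma~\ref{lemloc}~$(iii)$. Summing with $\kappa=1/6$, we obtain
\begin{equation}\label{eqdrift2}
\E\,\Phi_{3,1/6}(I')\ll T^2\,2^{-T/3}\,\Phi_{3,1/6}(I)+C_T\big(1+2^{-\tau/6}h(I,2\tau)^3\big).
\end{equation}

We fix $T$, then $\tau_0$, large enough in terms of $\eps$. Call $I$ \emph{deep} if $h(I,2\tau)^3>2^{\tau/6}$. Let $s$ be such that $f(s)$ is singular on average. By \eqref{eqDelta}, for either of the two functions $\Phi$ above and for any $R$, the indices $l$ such that $\Phi(I_l(s))<R$ have density zero.

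By \eqref{eqdrift1}, Lemma~\ref{lemdrift} applies to $\Phi_{3/2,\eps}$, with all intervals good and $3\lambda=2^{-(1/4-2\eps)T}$. The point $s$ belongs to the corresponding sets $E_m$ for all large $m$, and $E_m$ is a union of $O(2^{(3/4+2\eps)\tau_m})$ dyadic intervals of length $2^{-\tau_m}$. Here and below, the constants in $O(\cdot)$ do not depend on $m$. This proves the bound for the packing dimension. For the Hausdorff dimension we distinguish two cases.

Assume first that $I_m(s)$ is deep for infinitely many $m$. On a deep interval we have $\Phi_{3/2,\eps}\ge2^{(1/12-\eps)\tau}$. By Lemma~\ref{lemdrift}, the number of deep intervals of length $2^{-\tau_m}$ in $E_m$ is therefore
$$O\big(2^{(3/4+2\eps)\tau_m-(1/12-\eps)\tau_m}\big)=O\big(2^{(2/3+3\eps)\tau_m}\big).$$
The point $s$ lies in such an interval for infinitely many $m$. By the Hausdorff--Cantelli lemma, these points form a set of dimension at most $2/3+3\eps$.

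Assume now that $I_m(s)$ is not deep for $m\ge m_0$. By \eqref{eqdrift2}, intervals which are not deep are good for $\Phi_{3,1/6}$, with $3\lambda=2^{-(1/3-\eps)T}$. We apply Lemma~\ref{lemdrift} with $\tau_{m_0}$ in place of $\tau_0$. For all large $m$, the point $s$ then belongs to a union, independent of $s$, of $O(2^{(2/3+\eps)\tau_m})$ intervals of length $2^{-\tau_m}$. Taking the union over $m_0$, we see that these points form a set of dimension at most $2/3+\eps$.

Letting $\eps\to0$ concludes the proof of Theorem~\ref{th2}.\qed

\subsection{Some questions}

The main question left open is the exact value of the dimension. Is the Hausdorff dimension of the set of singular points on a nondegenerate curve in $\R^n$ always at most $1/(n+1)$? Our argument does not use the fact that the lattice with $a=\tau$ must keep a short vector while an almost tangent hyperplane is being approached. Taking advantage of this seems to require some independence between the lattices of the family.

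\medskip

A more modest aim would be a lower bound for the codimension in Theorem~\ref{th1} which does not depend on $n$. The gain from Theorem~\ref{th1} to Theorem~\ref{th2} suggests using an exponent $\beta$ which depends on the ratio $a/\tau$.

\medskip

Finally, one may ask for analogues of Lemma~\ref{lemkey} for weighted approximation and for manifolds of matrices.

\begin{thebibliography}{99}

\bibitem{Baker} R. C. Baker, \emph{Metric Diophantine approximation on manifolds}, J. London Math. Soc. (2) \textbf{14} (1976), 43--48.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. \textbf{187} (2012), 37--59.

\bibitem{Bernik} V. I. Bernik, \emph{Application of the Hausdorff dimension in the theory of Diophantine approximations}, Acta Arith. \textbf{42} (1983), 219--253.

\bibitem{BKM} V. Bernik, D. Kleinbock and G. A. Margulis, \emph{Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions}, Internat. Math. Res. Notices (2001), 453--486.

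\bibitem{Cheung} Y. Cheung, \emph{Hausdorff dimension of the set of singular pairs}, Ann. of Math. \textbf{173} (2011), 127--167.

\bibitem{CC} Y. Cheung and N. Chevallier, \emph{Hausdorff dimension of singular vectors}, Duke Math. J. \textbf{165} (2016), 2273--2329.

\bibitem{Dani} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. reine angew. Math. \textbf{359} (1985), 55--89.

\bibitem{DS} H. Davenport and W. M. Schmidt, \emph{Dirichlet's theorem on Diophantine approximation II}, Acta Arith. \textbf{16} (1970), 413--424.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. \textbf{133} (2017), 253--277.

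\bibitem{Khalil} O. Khalil, \emph{Bounded and divergent trajectories and expanding curves on homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{373} (2020), 7473--7525.

\bibitem{Khintchine} A. Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo \textbf{50} (1926), 170--195.

\bibitem{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, \emph{Singular vectors on manifolds and fractals}, Israel J. Math. \textbf{245} (2021), 589--613.

\bibitem{KW} D. Kleinbock and B. Weiss, \emph{Dirichlet's theorem on Diophantine approximation and homogeneous flows}, J. Mod. Dyn. \textbf{2} (2008), 43--62.

\bibitem{MM} A. Marnat and N. Moshchevitin, \emph{An optimal bound for the ratio between ordinary and uniform exponents of Diophantine approximation}, Mathematika \textbf{66} (2020), 818--854.

\bibitem{Roy} D. Roy, \emph{Approximation to real numbers by cubic algebraic integers I}, Proc. London Math. Soc. \textbf{88} (2004), 42--62.

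\bibitem{Shah} N. A. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. \textbf{177} (2009), 509--532.

\bibitem{SY} N. A. Shah and P. Yang, \emph{An upper bound of the Hausdorff dimension of singular vectors on affine subspaces}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).

\bibitem{Sprindzuk} V. G. Sprind\v{z}uk, \emph{Achievements and problems in Diophantine approximation theory}, Russian Math. Surveys \textbf{35} (1980), no.~4, 1--80.

\end{thebibliography}

\end{document}
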